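\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\hot}{\widehat{\otimes}}
\DeclareMathOperator{\ind}{ind}

\title[Null sequences and holomorphic germs]{Null sequences in inductive limits of Hilbert spaces and completeness of spaces of holomorphic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an inductive limit $Y$ of a sequence of separable Hilbert spaces such that neither $c_0(Y)$ nor $C(K,Y)$, for any infinite compact $K$, is bornological. This settles the problem of Bierstedt and Schmets for null sequences and for each individual compact space. The same method shows that completed projective tensor products of complete LB-spaces need not be bornological. It also shows that, for a separable Banach space $F$ with the bounded approximation property, all spaces of $F$-valued holomorphic germs on compact subsets of Fr\'echet spaces are complete if and only if $F$ is complemented in its bidual.
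\end{abstract}

\maketitle

\section{Introduction and formulation of main results}

An LB-space is a Hausdorff locally convex inductive limit $E=\ind_n E_n$ of an increasing sequence of Banach spaces, called the steps, with continuous inclusions. For a locally compact Hausdorff space $L$ we denote by $C_0(L,E)$ the space of continuous functions $f:L\to E$ vanishing at infinity, with the seminorms
\[
 f\mapsto\sup_{s\in L}p(f(s)),
\]
where $p$ is a continuous seminorm on $E$. We write $C(L,E)$ if $L$ is compact and $c_0(E)$ if $L=\N$.

A locally convex space is bornological if every seminorm which is bounded on bounded sets is continuous. Every LB-space has this property. An old problem of Bierstedt and Schmets (see \cite{Schmets,FW}) asks whether $C(K,E)$ is bornological when $K$ is compact and $E$ is an LB-space. Its basic case is the question whether $c_0(E)$ is bornological.

Mujica \cite{Mujica83} showed that $\ind_n C(K,E_n)$ is a dense topological subspace of $C(K,E)$. So the answer is positive if every compact subset of $E$ is compact in some step. Dierolf and Doma\'nski proved that $c_0(E)$ is bornological for Montel LB-spaces \cite{DD95} and for coechelon spaces \cite{DD97}, and further positive results are due to Frerick and Wengenroth \cite{FW}. The case $K=\beta\N$ is studied in \cite{DD93}, where it is solved for Montel spaces and left open for complete LB-spaces. Our first result decides the problem for all compact spaces at once.

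\begin{thm}
There is a complete LB-space $Y$, whose steps are separable Hilbert spaces, such that $c_0(Y)$ is not bornological. For a compact Hausdorff space $K$, the space $C(K,Y)$ is bornological if and only if $K$ is finite.
\end{thm}

For complete $E$ we have $C(K,E)=C(K)\hot_\varepsilon E$, so this is a statement about tensor products. For some Banach spaces $X$ it is known that $X\otimes_\varepsilon E$ need not even be a DF-space \cite{DFT}, but that cannot happen for $X=C(K)$. The projective tensor product of two LB-spaces is always bornological \cite{Groth}. Whether its completion is bornological was investigated by Mangino \cite{Mangino}, who obtained positive answers in special cases.

\begin{thm}
There is a complete LB-space $Z$ such that $c_0\hot_\pi Z$ and $L_1[0,1]\hot_\pi Z$ are not bornological, and $X\hot_\varepsilon Z$ is not bornological for any infinite-dimensional Banach space $X$.
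\end{thm}

The third problem concerns the LB-space $\cH(K,F)$ of germs of holomorphic functions around a nonempty compact subset $K$ of a Fr\'echet space $G$, with values in a Banach space $F$. Dineen \cite{Dineen} proved that it is complete for $F=\mathbb{C}$. Bonet, Doma\'nski and Mujica \cite{BDM} proved that it is complete if $G$ is quasinormable or if $F$ is complemented in its bidual. The general case was left open. We show that completeness can fail, for instance for $F=c_0$, and that their condition on $F$ is necessary in a large class of spaces.

\begin{thm}
Let $F$ be a separable complex Banach space which has the bounded approximation property or is a Banach lattice. Then $\cH(K,F)$ is complete for every nonempty compact subset $K$ of every complex Fr\'echet space if and only if $F$ is complemented in $F^{**}$.
\end{thm}

These statements are contained in Theorems \ref{ThmNull}, \ref{ThmTensor} and \ref{ThmGerms}. For complete LB-spaces, the three problems are related to the question, attributed to Grothendieck, whether regular LB-spaces are complete (see \cite{DD93,BDM,Wegner}). A positive answer to that question would have solved them positively, while a negative answer does not by itself decide them.

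Our construction resembles a device from the theory of weak$^*$ derived sets, used by Ostrovskii \cite{Ostrovskii} and developed by Silber \cite{Silber}. There the vectors carry several labels and are multiplied by unbounded weights which depend on an earlier label. A distinguished vector is reached by an iterated limit, and linear identities which persist on bounded sets show that the limits cannot be merged \cite[Proposition 5 and Lemma 6]{Silber}. In our construction a label also determines the first step in which a weight is in force. An iterated limit appears in Lemma \ref{LemmaNull}, and analogous identities in Proposition \ref{PropFunctional}.

\section{Proofs of main results}

The scalars are real or complex, except in the part on holomorphic germs, where they are complex. A linear functional is called bounded if it is bounded on bounded sets. We need the following criterion of Mujica \cite{Mujica84}.

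\begin{lemma}\label{LemmaMujica}
Let $E$ be the inductive limit of an increasing sequence of Banach spaces $E_n$. If there is a Hausdorff locally convex topology on $E$ in which the closed unit ball of every $E_n$ is compact, then $E$ is a complete LB-space.
\end{lemma}

Put $I=\N\times\N$. For $t\in\N$ let $V_t$ be a vector space with a basis $u,b_1,\dots,b_t$, and let $\varphi_0,\varphi_1,\dots,\varphi_t$ be the corresponding coordinate functionals. We use the same letters for all $t$. For $\lambda=(t,i)\in I$ put $V_\lambda=V_t$. For $n\in\N$ let $\Gamma_{n,\lambda}\subseteq V_\lambda$ consist of the vectors
\[
 u,\qquad j\,b_j\quad(j\le t),\qquad t\,(u-b_j)\quad(j\le\min\{n,t\}),
\]
together with the vector $i\,u$ in case $t\le n$. Here and below $i$ is a positive integer. Define
\[
 |v|_{n,\lambda}=\min\Big\{\Big(\sum_{\gamma\in\Gamma_{n,\lambda}}|a_\gamma|^2\Big)^{1/2};\ v=\sum_{\gamma\in\Gamma_{n,\lambda}}a_\gamma\gamma\Big\},\qquad v\in V_\lambda .
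\]
This is a quotient of a Euclidean norm, hence a Hilbert norm, and it is non-increasing in $n$. Directly from the definition, for $\lambda=(t,i)$ and $j\le t$ we have
\begin{equation}\label{EqUpper}
 |b_j|_{1,\lambda}\le\frac1j,\qquad |u-b_j|_{j,\lambda}\le\frac1t,\qquad |u|_{t,\lambda}\le\frac1i .
\end{equation}
By the Cauchy--Schwarz inequality, every $\varphi\in V_\lambda^*$ satisfies
\begin{equation}\label{EqLower}
 |\varphi(v)|\le\Big(\sum_{\gamma\in\Gamma_{n,\lambda}}|\varphi(\gamma)|^2\Big)^{1/2}|v|_{n,\lambda},\qquad v\in V_\lambda .
\end{equation}

Let $V=\prod_{\lambda\in I}V_\lambda$ and let $\iota_\lambda:V_\lambda\to V$ be the coordinate embeddings. Set
\begin{align*}
 Y_n&=\Big\{z\in V;\ \sum_{\lambda}|z_\lambda|_{n,\lambda}^2<\infty\Big\}, & Y&=\ind_n Y_n,\\
 Z_n&=\Big\{z\in V;\ \norm{z}_n:=\sup_{\lambda}|z_\lambda|_{n,\lambda}<\infty\Big\}, & Z&=\ind_n Z_n .
\end{align*}
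With their natural norms, the $Y_n$ are separable Hilbert spaces and the $Z_n$ are Banach spaces. Their closed unit balls are compact in the product topology of $V$. Thus $Y$ and $Z$ are complete LB-spaces by Lemma \ref{LemmaMujica}.

The failure of bornologicity will come from one auxiliary space. Call a family $\rho=(\rho_\lambda)_{\lambda\in I}$ of seminorms on the spaces $V_\lambda$ \emph{dominated} if there are constants $M_n$ such that
\[
 \rho_\lambda\le M_n|\cdot|_{n,\lambda}\qquad\text{for all } n\in\N,\ \lambda\in I .
\]
The spaces $V_\lambda$ are finite-dimensional, so it is enough to check this, for each $n$, outside a finite subset of $I$ which may depend on $n$. We write $\rho(z)=\sup_\lambda\rho_\lambda(z_\lambda)$. This is a continuous seminorm on both $Y$ and $Z$. Let
\[
 D=\{z\in V;\ (\rho_\lambda(z_\lambda))_{\lambda\in I}\in c_0(I)\text{ for every dominated }\rho\},
\]
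with the topology given by the seminorms $z\mapsto\rho(z)$. Let $D_0$ be the subspace of finitely supported elements.

\begin{lemma}\label{LemmaD}
The space $D$ has the following properties.
\begin{enumerate}
\item It is Hausdorff and complete. Every $z\in D$ is the limit of its truncations to the sets $\{1,\dots,m\}^2$, so $D_0$ is dense in $D$.
\item Every bounded subset of $D$ is contained and bounded in some $Z_n$.
\item Let $S$ be a linear map from $D_0$ into a locally convex space. If $S$ is continuous for each of the norms $\norm{\cdot}_n$, then it is continuous for the topology of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A family with only one nonzero seminorm is dominated, so the coordinate maps are continuous. A Cauchy net therefore has a coordinatewise limit $z$. For each dominated $\rho$ the convergence in $\rho_\lambda$ is uniform in $\lambda$. Hence $z\in D$ and the net converges to $z$. The claim about truncations follows from the definition of $D$.

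(2) Suppose that $B\subseteq D$ is not a bounded subset of any $Z_n$. Choose $z^n\in B$ and $\lambda_n\in I$ with $|z^n_{\lambda_n}|_{n,\lambda_n}>n$. If $\lambda$ occurs in the sequence $(\lambda_n)$, let $\rho_\lambda=|\cdot|_{n,\lambda}$ for the least $n$ with $\lambda_n=\lambda$. Otherwise let $\rho_\lambda=0$. For each $m$ we have $\rho_\lambda\le|\cdot|_{m,\lambda}$ outside $\{\lambda_1,\dots,\lambda_m\}$, so $\rho$ is dominated. As $\rho(z^n)>n$, the set $B$ is unbounded in $D$.

(3) Let $p$ be a continuous seminorm on the target space, and choose $M_n>0$ with $p(Sz)\le M_n\norm{z}_n$ on $D_0$. The seminorms
\[
 \rho_\lambda(v)=\inf\Big\{\sum_{n=1}^N2^nM_n|v_n|_{n,\lambda};\ N\in\N,\ v=\sum_{n=1}^Nv_n\Big\}
\]
form a dominated family. Let $z\in D_0$ and $\rho(z)<1$. By decomposing its finitely many nonzero coordinates we write $z$ as a finite sum of vectors $z^n\in D_0$ with $M_n\norm{z^n}_n\le2^{-n}$. Hence $p(Sz)\le1$.
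\end{proof}

Let $\bu\in V$ be the element all of whose coordinates equal $u$. Let $\bu^m\in D_0$ be its truncation to $\{1,\dots,m\}^2$.

\begin{lemma}\label{LemmaNull}
The element $\bu$ belongs to $D$. In particular, $\bu^m\to\bu$ in $D$.
\end{lemma}

\begin{proof}
Let $\rho$ be dominated, with constants $M_n$. By \eqref{EqUpper} we have two estimates:
\[
 \rho_{(t,i)}(u)\le\frac{M_1}{j}+\frac{M_j}{t}\quad(j\le t),\qquad\qquad \rho_{(t,i)}(u)\le\frac{M_t}{i}.
\]
Given $\delta>0$, choose first $j$ with $M_1/j<\delta/2$ and then $t_0\ge j$ with $M_j/t_0<\delta/2$. The first estimate gives $\rho_{(t,i)}(u)<\delta$ for all $t\ge t_0$ and all $i$. For each of the finitely many $t<t_0$, the second estimate gives the same inequality for all but finitely many $i$.
\end{proof}

\begin{prop}\label{PropFunctional}
There are a linear functional $\Phi$ on $D$ and constants $C_n$ such that $\Phi$ vanishes on $D_0$, $\Phi(\bu)=1$, and
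\[
 |\Phi(z)|\le C_n\norm{z}_n\qquad\text{for all } n\in\N,\ z\in D\cap Z_n .
\]
In particular, $\Phi$ is bounded and discontinuous.
\end{prop}

\begin{proof}
We first show that every $z\in D$ satisfies the identities
\begin{equation}\label{EqIdentities}
 \lim_{i\to\infty}\varphi_j(z_{(t,i)})=0,\qquad 1\le j\le t .
\end{equation}
Fix $t$ and $j$. The functional $\varphi_j$ vanishes on all elements of $\Gamma_{n,(t,i)}$ other than $jb_j$ and $t(u-b_j)$. By \eqref{EqLower} we get $|\varphi_j(v)|\le2t\,|v|_{n,(t,i)}$ for all $n$ and $i$. So the family equal to $|\varphi_j|$ at the indices $(t,i)$, $i\in\N$, and to zero elsewhere is dominated. This proves \eqref{EqIdentities}.

Now let $t>n$ and consider $\psi_n=\varphi_0+\varphi_1+\dots+\varphi_n\in V_t^*$. Since $t>n$, the set $\Gamma_{n,(t,i)}$ consists only of $u$, the vectors $jb_j$ with $j\le t$, and the vectors $t(u-b_j)$ with $j\le n$. We have
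\[
 \psi_n(u)=1,\qquad
 \psi_n(jb_j)=\begin{cases}j,&j\le n,\\0,&j>n,\end{cases}
 \qquad \psi_n(t(u-b_j))=0\quad(j\le n).
\]
Thus \eqref{EqLower} gives $|\psi_n(v)|\le C_n|v|_{n,(t,i)}$, where $C_n=(1+\sum_{j=1}^nj^2)^{1/2}$ depends neither on $t$ nor on $i$. Together with \eqref{EqIdentities}, this yields for $z\in D\cap Z_n$ and $t>n$
\[
 \limsup_{i\to\infty}|\varphi_0(z_{(t,i)})|=\limsup_{i\to\infty}|\psi_n(z_{(t,i)})|\le C_n\norm{z}_n .
\]
By Lemma \ref{LemmaD}(2) each element of $D$ lies in some $Z_n$. Hence
\[
 \nu(z)=\limsup_{t\to\infty}\ \limsup_{i\to\infty}|\varphi_0(z_{(t,i)})|
\]
is a finite seminorm on $D$, and $\nu\le C_n\norm{\cdot}_n$ on $D\cap Z_n$. It vanishes on $D_0$ and $\nu(\bu)=1$. The Hahn--Banach theorem provides $\Phi$ with $|\Phi|\le\nu$ and $\Phi(\bu)=1$. This functional is bounded by Lemma \ref{LemmaD}(2) and discontinuous by Lemma \ref{LemmaNull}.
\end{proof}

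\begin{lemma}\label{LemmaTransfer}
Let $W$ be a complete Hausdorff locally convex space. Let $R:W\to D$ be a continuous linear map, and let $S:D_0\to W$ be a linear map which is continuous for each of the norms $\norm{\cdot}_n$. If $RSz=z$ for all $z\in D_0$, then $W$ admits a bounded discontinuous linear functional. In particular, $W$ is not bornological.
\end{lemma}

\begin{proof}
By Lemma \ref{LemmaD}, $S$ extends to a continuous linear map $S:D\to W$, and $RS$ is the identity on $D$. The functional $\Phi R$ is bounded. It is not continuous, because $(\Phi R)S=\Phi$ is not.
\end{proof}

This is enough for the first main result. Note that for finite $K$ the space $C(K,Y)$ is a finite power of $Y$, and so it is bornological.

\begin{theorem}\label{ThmNull}
Let $L$ be an infinite locally compact Hausdorff space. Then $C_0(L,Y)$ admits a bounded discontinuous linear functional. In particular, $c_0(Y)$ is not bornological, and neither is $C(K,Y)$ for any infinite compact Hausdorff space $K$.
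\end{theorem}

\begin{proof}
The space $C_0(L,Y)$ is complete, as $Y$ is. Choose pairwise disjoint nonempty open sets $O_\lambda\subseteq L$, $\lambda\in I$, and points $s_\lambda\in O_\lambda$. Choose continuous functions $f_\lambda:L\to[0,1]$ with compact support in $O_\lambda$ and $f_\lambda(s_\lambda)=1$. For $z\in D_0$ and $f\in C_0(L,Y)$ put
\[
 (Sz)(s)=\sum_\lambda f_\lambda(s)\,\iota_\lambda z_\lambda,\qquad (Rf)_\lambda=f(s_\lambda)_\lambda .
\]
For each $s$ at most one summand is nonzero, so the norm of $(Sz)(s)$ in $Y_n$ is at most $\norm{z}_n$. Thus $S$ is continuous for each $\norm{\cdot}_n$. Clearly $RSz=z$.

Let $\rho$ be dominated. The map $y\mapsto(\rho_\lambda(y_\lambda))_\lambda$ sends $Y$ into $\ell_2(I)\subseteq c_0(I)$. It is continuous into $c_0(I)$, since $|\rho_\lambda(y_\lambda)-\rho_\lambda(y'_\lambda)|\le\rho(y-y')$. The image of the compact set $f(L)\cup\{0\}$ is therefore compact in $c_0(I)$, and so
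\[
 \Big(\sup_{s\in L}\rho_\lambda(f(s)_\lambda)\Big)_{\lambda\in I}\in c_0(I).
\]
It follows that $Rf\in D$. Moreover $\rho(Rf)\le\sup_s\rho(f(s))$, so $R$ is continuous and Lemma \ref{LemmaTransfer} applies.
\end{proof}

We turn to tensor products. Let $X$ be a Banach space. The injective and the projective topology on $X\otimes Z$ are given by the seminorms
\[
 p_\varepsilon(w)=\sup_{\norm{x^*}\le1}p\big((x^*\otimes\mathrm{id})w\big),\qquad
 p_\pi(w)=\inf\Big\{\sum_k\norm{x^k}\,p(z^k);\ w=\sum_kx^k\otimes z^k\Big\},
\]
where $p$ is a continuous seminorm on $Z$. The maps in the next proof are modelled on those by which Cembranos \cite{Cembranos}, Freniche \cite{Freniche} and Emmanuele \cite{Emmanuele} found complemented copies of $c_0$ in Banach spaces of vector-valued functions.

\begin{theorem}\label{ThmTensor}
The spaces $c_0\hot_\pi Z$, $L_1[0,1]\hot_\pi Z$ and $X\hot_\varepsilon Z$, where $X$ is any infinite-dimensional Banach space, admit bounded discontinuous linear functionals. In particular, they are not bornological.
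\end{theorem}

\begin{proof}
Let $X$ be an infinite-dimensional Banach space. The Josefson--Nissenzweig theorem (see \cite{Diestel}) gives a weak$^*$ null sequence of norm one functionals on $X$, which we index as $(x_\lambda^*)_{\lambda\in I}$. Choose $x_\lambda\in X$ with $\norm{x_\lambda}\le2$ and $x_\lambda^*(x_\lambda)=1$. Define $R:X\otimes Z\to D$ and $S:D_0\to X\otimes Z$ by
\[
 R(x\otimes z)=(x_\lambda^*(x)z_\lambda)_{\lambda\in I},\qquad Sz=\sum_\lambda x_\lambda\otimes\iota_\lambda z_\lambda .
\]
The values of $R$ lie in $D$, because $(x^*_\lambda(x))_\lambda\in c_0(I)$ and $\rho(z)<\infty$ for $z\in Z$ and dominated $\rho$. We have $RSz=z$ and $\rho(Rw)\le\rho_\varepsilon(w)\le\rho_\pi(w)$. As $D$ is complete, $R$ extends continuously to both completed tensor products.

By Lemma \ref{LemmaTransfer} it remains to estimate $S$. Let $p$ be a seminorm on $Z$ with $p\le M_n\norm{\cdot}_n$ on $Z_n$ for each $n$, and let $z\in D_0$ have support $J$. Since $(x^*\otimes\mathrm{id})Sz=(x^*(x_\lambda)z_\lambda)_\lambda$, we get $p_\varepsilon(Sz)\le2M_n\norm{z}_n$. This settles the injective case.

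In the projective case we make particular choices of $x_\lambda$ and $x_\lambda^*$. For $\theta\in\{-1,1\}^J$ put $\theta z=\sum_{\lambda\in J}\theta_\lambda\iota_\lambda z_\lambda$, so that $\norm{\theta z}_n=\norm{z}_n$. If $X=c_0(I)$, take the unit vectors and the coordinate functionals. Then
\[
 Sz=2^{-|J|}\sum_\theta\Big(\sum_{\lambda\in J}\theta_\lambda x_\lambda\Big)\otimes\theta z .
\]
If $X=L_1[0,1]$, let $x_\lambda$ be the Rademacher functions and let $x_\lambda^*$ be integration against $x_\lambda$. These functionals are weak$^*$ null, and
\[
 Sz=\sum_\theta 1_{\Omega_\theta}\otimes\theta z,\qquad\text{where }\ \Omega_\theta=\{s;\ x_\lambda(s)=\theta_\lambda\text{ for all }\lambda\in J\}.
\]
In both cases $p_\pi(Sz)\le M_n\norm{z}_n$.
\end{proof}

The rest of this section deals with holomorphic germs. Let $G$ be a Fr\'echet space with a fundamental sequence of seminorms $q_1\le q_2\le\cdots$, let $K\subseteq G$ be nonempty and compact, and let $F$ be a Banach space. Then
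\[
 \cH(K,F)=\ind_n\cH^\infty(U_n,F),\qquad U_n=K+\{g\in G;\ q_n(g)<1/n\},
\]
where $\cH^\infty(U_n,F)$ is the Banach space of bounded holomorphic maps with the supremum norm. Let $\cL_n$ be the Banach space of linear maps $T:G\to F$ with
\[
 \norm{T}_{\cL_n}=\sup\{\norm{Tg};\ q_n(g)\le1\}<\infty,
\]
and put $\cL_{\mathrm{ind}}(G,F)=\ind_n\cL_n$. The evaluations $T\mapsto Tg$ are continuous on this space.

\begin{lemma}\label{LemmaLinear}
If $\cH(K,F)$ is sequentially complete, then so is $\cL_{\mathrm{ind}}(G,F)$.
\end{lemma}

\begin{proof}
As $q_n$ is bounded on $U_n$, restriction maps $\cL_n$ continuously into $\cH^\infty(U_n,F)$. Fix $g^0\in K$. By the Cauchy inequality, $f\mapsto df(g^0)$ maps $\cH^\infty(U_n,F)$ into $\cL_n$ with norm at most $n$. The second map is a left inverse of the first. Hence $\cL_{\mathrm{ind}}(G,F)$ is isomorphic to a complemented subspace of $\cH(K,F)$.
\end{proof}

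We distinguish whether or not $F$ contains an isomorphic copy of $c_0$. In the first case we use a theorem of Rosenthal \cite{Rosenthal}: a bounded operator from $\ell_\infty$ into a Banach space with no copy of $\ell_\infty$ maps the unit vectors to a norm null sequence.

\begin{prop}\label{PropWithC0}
There is a Fr\'echet space $G$ such that $\cL_{\mathrm{ind}}(G,F)$ is not sequentially complete whenever $F$ contains a copy of $c_0$ and no copy of $\ell_\infty$.
\end{prop}

\begin{proof}
Let $G$ be the Fr\'echet space of all $g\in\prod_\lambda V_\lambda^*$ such that
\[
 q_n(g)=\sup\{|g_\lambda(v)|;\ \lambda\in I,\ |v|_{n,\lambda}\le1\}<\infty\qquad\text{for all } n\in\N .
\]
We write $\iota_\lambda$ also for the embedding of $V_\lambda^*$ into $G$. Let $(x_\lambda)_{\lambda\in I}$ in $F$ be equivalent to the unit vector basis of $c_0(I)$, and let $(x_\lambda^*)$ be a bounded family of biorthogonal functionals in $F^*$. The formula
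\[
 (Sz)g=\sum_\lambda g_\lambda(z_\lambda)\,x_\lambda
\]
defines a bounded map $S:(D_0,\norm{\cdot}_n)\to\cL_n$ for each $n$. By Lemmata \ref{LemmaD}(3) and \ref{LemmaNull}, $(S\bu^m)_m$ is a Cauchy sequence in $\cL_{\mathrm{ind}}(G,F)$.

For $T\in\cL_n$ define $RT\in V$ by
\[
 \varphi\big((RT)_\lambda\big)=x_\lambda^*(T\iota_\lambda\varphi),\qquad\varphi\in V_\lambda^* .
\]
Then $\norm{RT}_n\le\sup_\lambda\norm{x_\lambda^*}\,\norm{T}_{\cL_n}$, and $RSz=z$ for $z\in D_0$.

We claim that $RT\in D$. Given a dominated $\rho$, choose $g_\lambda\in V_\lambda^*$ with $|g_\lambda|\le\rho_\lambda$ and $g_\lambda((RT)_\lambda)=\rho_\lambda((RT)_\lambda)$. Then $(a_\lambda g_\lambda)_\lambda\in G$ for all $a\in\ell_\infty(I)$, and $a\mapsto T((a_\lambda g_\lambda)_\lambda)$ is a bounded operator from $\ell_\infty(I)$ into $F$. By Rosenthal's theorem, $(\norm{T\iota_\lambda g_\lambda})_\lambda\in c_0(I)$. Since $\rho_\lambda((RT)_\lambda)=x_\lambda^*(T\iota_\lambda g_\lambda)$, the claim follows.

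By Proposition \ref{PropFunctional}, $\Phi R$ is continuous on each $\cL_n$, and hence on $\cL_{\mathrm{ind}}(G,F)$. The same is true of the maps $T\mapsto(RT)_\lambda$. If $S\bu^m$ converged to some $T$, we would get $RT=\bu$, and thus
\[
 1=\Phi(RT)=\lim_m\Phi(RS\bu^m)=\lim_m\Phi(\bu^m)=0 . \qedhere
\]
\end{proof}

In the second case we build the first estimate from the proof of Lemma \ref{LemmaNull} directly into a Fr\'echet space. We use the Bessaga--Pe\l czy\'nski theorem (see \cite{Diestel}): in a Banach space with no copy of $c_0$, every weakly unconditionally Cauchy series converges.

\begin{prop}\label{PropWithoutC0}
Let $F$ contain no copy of $c_0$, and suppose that $\cL_{\mathrm{ind}}(G,F)$ is sequentially complete for every Fr\'echet space $G$. Then for each $\delta>0$ there is a bounded operator $\Lambda:\ell_\infty(F)\to F$ such that
\[
 \norm{\Lambda x-\lim_m x_m}\le3\delta\norm{x}_\infty\qquad\text{for every convergent sequence } x \text{ in } F .
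\]
\end{prop}

\begin{proof}
By an array we mean a bounded family $a=(a(l,m))_{l<m}$ in $F$, where $l,m\in\N$. We call $l$ the row index. For $x\in\ell_\infty(F)$ let $\Delta x$ be the array $\Delta x(l,m)=x_m-x_l$. Let $G$ consist of all $g=(x,a^1,a^2,\dots)$, where $x\in\ell_\infty(F)$ and the $a^k$ are arrays, such that
\[
 q_n(g)=\max\Big\{\norm{x}_\infty,\ \sup_{k\in\N}k\norm{a^k}_\infty,\ \max_{k\le n}\,\sup_{l<m}\,l\,\norm{\Delta x(l,m)-a^k(l,m)}\Big\}
\]
is finite for every $n$. With these norms $G$ is a Fr\'echet space.

Put $T_lg=x_l$. For $l<m$ and any $k$, the operator $T_m-T_l$ is the sum of $g\mapsto a^k(l,m)$ and $g\mapsto\Delta x(l,m)-a^k(l,m)$. The first has norm at most $1/k$ in $\cL_1$, and the second has norm at most $1/l$ in $\cL_k$. So a seminorm $p$ with $p\le M_n\norm{\cdot}_{\cL_n}$ on $\cL_n$ for each $n$ satisfies
\[
 p(T_m-T_l)\le\frac{M_1}{k}+\frac{M_k}{l}.
\]
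Choosing first $k$ and then $l$ large, we see that $(T_l)$ is a Cauchy sequence in $\cL_{\mathrm{ind}}(G,F)$. By assumption it has a limit $T$, and necessarily $Tg=\lim_mx_m$.

The finite sums $\sum_nB_n$ with $B_n\in\cL_n$ and $\norm{B_n}_{\cL_n}\le\delta2^{-n}/(2n)$ form a neighbourhood of zero. Hence there are $l$ and $N$ such that
\[
 T-T_l=\sum_{n=1}^NB_n,\qquad\norm{B_n}_{\cL_n}\le\frac{\delta\,2^{-n}}{2n}.
\]

Let $\mathcal{A}$ be the space of arrays with finitely many nonzero rows, with the supremum norm. For $a\in\mathcal{A}$ let $e_k(a)\in G$ have $a^k=a$ and all other components zero. Then $q_n(e_k(a))=k\norm{a}_\infty$ for $n<k$. Therefore
\[
 Qa=\sum_{1\le n<k\le N}B_ne_k(a)
\]
defines a bounded operator $Q:\mathcal{A}\to F$.

Let $x$ be an eventually constant sequence. Then $\Delta x\in\mathcal{A}$, so
\[
 h_n(x)=(x,\underbrace{\Delta x,\dots,\Delta x}_{n\text{ times}},0,0,\dots)
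\]
belongs to $G$, and $q_n(h_n(x))\le2n\norm{x}_\infty$. For $n\le N$ we have $h_N(x)=h_n(x)+\sum_{k=n+1}^Ne_k(\Delta x)$. Applying $T-T_l$ to $h_N(x)$, we obtain
\begin{equation}\label{EqApprox}
 \norm{\lim_mx_m-x_l-Q\Delta x}=\Big\lVert\sum_{n=1}^NB_nh_n(x)\Big\rVert\le\delta\norm{x}_\infty .
\end{equation}

There is $r\in\N$ such that $\norm{Qa}\le\delta\norm{a}_\infty$ for all $a\in\mathcal{A}$ whose first $r$ rows vanish. Indeed, otherwise there would be norm one arrays $a_1,a_2,\ldots\in\mathcal{A}$, supported on disjoint sets of rows, with $\norm{Qa_s}>\delta$ for all $s$. The series $\sum_sQa_s$ would be weakly unconditionally Cauchy and divergent, which is impossible in $F$.

For $x\in\ell_\infty(F)$ let $\Delta_rx\in\mathcal{A}$ agree with $\Delta x$ in the first $r$ rows and vanish elsewhere. Define
\[
 \Lambda x=x_l+Q\Delta_rx .
\]
This is a bounded operator on the whole of $\ell_\infty(F)$. If $x$ is eventually constant, then $\norm{Q(\Delta x-\Delta_rx)}\le2\delta\norm{x}_\infty$, and \eqref{EqApprox} gives the required inequality. It extends to all convergent sequences by density.
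\end{proof}

The two cases combine to give the last main result.

\begin{theorem}\label{ThmGerms}
Let $F$ be a separable complex Banach space which has the bounded approximation property or is a Banach lattice. The following are equivalent.
\begin{enumerate}
\item $\cH(K,F)$ is complete for every nonempty compact subset $K$ of every complex Fr\'echet space.
\item $\cH(K,F)$ is sequentially complete for every such $K$.
\item $F$ is complemented in $F^{**}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(3)\Rightarrow(1)$ is the theorem of \cite{BDM} quoted in the introduction, and $(1)\Rightarrow(2)$ is trivial.

Assume (2). By Lemma \ref{LemmaLinear}, $\cL_{\mathrm{ind}}(G,F)$ is sequentially complete for every Fr\'echet space $G$. Being separable, $F$ contains no copy of $\ell_\infty$. So by Proposition \ref{PropWithC0} it contains no copy of $c_0$. A Banach lattice with no copy of $c_0$ is complemented in its bidual \cite[Theorem 1.c.4]{LT}, which finishes the lattice case.

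In the other case there are $C\ge1$ and finite rank operators $P_m$ on $F$, of norm at most $C$, converging pointwise to the identity. Their second adjoints map $F^{**}$ into $F$. Take $\Lambda$ from Proposition \ref{PropWithoutC0} with $\delta=1/(6C)$, and define a bounded operator $P:F^{**}\to F$ by
\[
 Px^{**}=\Lambda\big((P_m^{**}x^{**})_{m=1}^\infty\big).
\]
For $x\in F$ we have $\norm{Px-x}\le\norm{x}/2$. Hence $P|_F$ is invertible, and $(P|_F)^{-1}P$ is a projection of $F^{**}$ onto $F$.
\end{proof}

\section{Remarks and open problems}

Dierolf and Doma\'nski \cite{DD93} considered three statements: (a) every regular LB-space is complete; (b) every operator between complete LB-spaces which maps bounded sets to relatively compact sets factors through a Montel LB-space; (c) $C(\beta\N,E)$ is bornological for every complete LB-space $E$. Here an LB-space is regular if each bounded set is contained and bounded in a step. They proved that (a) implies (b) and that (b) implies (c). Theorem \ref{ThmNull} refutes the weakest of these statements, and with it the other two. The literature also contains claims that regular LB-spaces are always sequentially complete. Their proofs are known to have gaps (see \cite[Section 1]{Wegner}), and the regular space $\cL_{\mathrm{ind}}(G,c_0)$ of Proposition \ref{PropWithC0} is a counterexample.

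The approximation property entered the proof of Theorem \ref{ThmGerms} only in the last paragraph, where it converts the operator $\Lambda$ into an operator on $F^{**}$. We do not know whether it can be omitted.

\begin{question}
Let $F$ be a separable complex Banach space such that $\cH(K,F)$ is complete for every nonempty compact subset $K$ of every Fr\'echet space. Must $F$ be complemented in $F^{**}$?
\end{question}

By Theorem \ref{ThmTensor}, the space $X\hot_\varepsilon E$ is bornological for all complete LB-spaces $E$ only if the Banach space $X$ is finite-dimensional. For the projective tensor product, the theorem excludes the spaces $X$ with a complemented copy of $c_0$ or of $L_1[0,1]$. All of these fail the Radon--Nikod\'ym property.

\begin{question}
Let $X$ be a Banach space with the Radon--Nikod\'ym property, for instance $X=\ell_2$. Is $X\hot_\pi E$ bornological for every complete LB-space $E$?
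\end{question}

\begin{thebibliography}{99}

\bibitem{BDM} J. Bonet, P. Doma\'nski and J. Mujica, \emph{Complete spaces of vector-valued holomorphic germs}, Math. Scand. 75 (1994), 150--160.

\bibitem{Cembranos} P. Cembranos, \emph{$C(K,E)$ contains a complemented copy of $c_0$}, Proc. Amer. Math. Soc. 91 (1984), 556--558.

\bibitem{DFT} A. Defant, K. Floret and J. Taskinen, \emph{On the injective tensor product of (DF)-spaces}, Arch. Math. 57 (1991), 149--154.

\bibitem{DD93} S. Dierolf and P. Doma\'nski, \emph{Factorization of Montel operators}, Studia Math. 107 (1993), 15--32.

\bibitem{DD95} S. Dierolf and P. Doma\'nski, \emph{Bornological spaces of null sequences}, Arch. Math. 65 (1995), 46--52.

\bibitem{DD97} S. Dierolf and P. Doma\'nski, \emph{Null sequences in coechelon spaces}, Math. Nachr. 184 (1997), 167--176.

\bibitem{Diestel} J. Diestel, \emph{Sequences and Series in Banach Spaces}, Graduate Texts in Math. 92, Springer, 1984.

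\bibitem{Dineen} S. Dineen, \emph{Holomorphic germs on compact subsets of locally convex spaces}, in: Functional Analysis, Holomorphy, and Approximation Theory, Lecture Notes in Math. 843, Springer, 1981, 247--263.

\bibitem{Emmanuele} G. Emmanuele, \emph{On complemented copies of $c_0$ in $L^p_X$, $1\le p<\infty$}, Proc. Amer. Math. Soc. 104 (1988), 785--786.

\bibitem{Freniche} F. J. Freniche, \emph{Barrelledness of the space of vector valued and simple functions}, Math. Ann. 267 (1984), 479--486.

\bibitem{FW} L. Frerick and J. Wengenroth, \emph{(LB)-spaces of vector-valued continuous functions}, Bull. London Math. Soc. 40 (2008), 505--515.

\bibitem{Groth} A. Grothendieck, \emph{Produits tensoriels topologiques et espaces nucl\'eaires}, Mem. Amer. Math. Soc. 16 (1955).

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

\bibitem{Mangino} E. M. Mangino, \emph{Complete projective tensor product of (LB)-spaces}, Arch. Math. 64 (1995), 33--41.

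\bibitem{Mujica83} J. Mujica, \emph{Spaces of continuous functions with values in an inductive limit}, in: Functional Analysis, Holomorphy, and Approximation Theory, Lecture Notes in Pure and Appl. Math. 83, Dekker, 1983, 359--367.

\bibitem{Mujica84} J. Mujica, \emph{A completeness criterion for inductive limits of Banach spaces}, in: Functional Analysis, Holomorphy and Approximation Theory II, North-Holland Math. Stud. 86, 1984, 319--329.

\bibitem{Ostrovskii} M. I. Ostrovskii, \emph{Weak$^*$ closures and derived sets in dual Banach spaces}, Note Mat. 31 (2011), 129--138.

\bibitem{Rosenthal} H. P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. 37 (1970), 13--36.

\bibitem{Schmets} J. Schmets, \emph{Spaces of Vector-Valued Continuous Functions}, Lecture Notes in Math. 1003, Springer, 1983.

\bibitem{Silber} Z. Silber, \emph{Weak$^*$ derived sets of convex sets in duals of non-reflexive spaces}, J. Funct. Anal. 281 (2021), 109259.

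\bibitem{Wegner} S.-A. Wegner, \emph{A homological approach to (Grothendieck's) completeness problem for regular LB-spaces}, arXiv:2512.13161.

\end{thebibliography}

\end{document}
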